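\documentclass[12pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\veps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
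\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Controllability of the cubic Schr\"odinger equation]{On global approximate controllability for the cubic Schr\"odinger equation from an arbitrary open set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Approximate controllability; Nonlinear Schr\"odinger equation; Geometric optics; Caustics}

\begin{abstract}
We show that the cubic Schr\"odinger equation on a closed connected Riemannian manifold of dimension at least two can be steered from any smooth state to any neighbourhood of any other, in any positive time, by a force supported in any non-empty open set. No geometric control condition and no smallness of the data are required. The main step is to generate a prescribed low frequency wave outside the control set by the interaction of three high frequency beams, which are allowed to pass through caustics.
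\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\noindent
The cubic Schr\"odinger equation with an interior control $f$ is
\begin{align} \label{eq_NLS}
\left\{
\begin{aligned}
i\p_t u + \tfrac12 \Delta u &= \kappa |u|^2u + f, & & \text{in } (0,T)\times M,\\
u(0) &= u_0, & & \text{in } M.
\end{aligned}
\right.
\end{align}
Throughout the paper $M$ is a smooth, compact and connected Riemannian manifold without boundary, of dimension $d\geq 2$. The operator $\Delta\leq 0$ is the Laplace--Beltrami operator, and $\kappa\neq 0$ is a real constant of either sign. The control is supported in a non-empty open set $\omega\subset M$. The standard facts that we use, including the local theory of \eqref{eq_NLS}, are collected in the appendix, section \ref{sec_app}.

\bigskip
\noindent
Our subject is approximate controllability, that is, the question of whether the states $u(T)$ that can be reached from $u_0$ are dense. For the linear equation the answer is positive for every $M$, $\omega$ and $T$. As in Runge approximation, the density is dual to a unique continuation property, and quantitative unique continuation bounds the cost (see \cite{LL}). Exact controllability depends on the geometry. It holds under the geometric control condition, which asks that every geodesic meets $\omega$ \cite{Le}, and it fails on a sphere if a great circle misses $\ov\omega$ (see the survey \cite{La2}).

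The duality argument is not available for the nonlinear equation, and the global results have relied on geometric assumptions. Dehman, G\'erard and Lebeau \cite{DGL} proved exact controllability in large time for defocusing equations on surfaces, and Laurent \cite{La1} treated some three dimensional manifolds. They assume the geometric control condition and a unique continuation property, and Loyola \cite{Lo} showed that the second assumption follows from the first. Very recently Niu and Xiang \cite{NX} proved small time global controllability of the cubic equation on a torus with a localized control, by a high frequency version of the return method. Another line of work applies the saturation method of Agrachev and Sarychev \cite{AS} to forces in a finite dimensional space, see \cite{Sa} for the torus and \cite{BDP} for compact manifolds. There new directions arise as pointwise products of old ones, which does not enlarge their supports.

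The main result, proved in section \ref{sec_control}, is that approximate controllability needs no geometric assumption.

\begin{restatable}{thm}{thmOne} \label{thm_main}
Let $\omega\subset M$ be open and non-empty. For all $u_0,u_1\in C^\infty(M)$, $T>0$, $k\in\mathbb N$ and $\eta>0$, there is an $f\in C_c^\infty((0,T)\times\omega)$ such that \eqref{eq_NLS} has a smooth solution on $[0,T]$, and
$$
\|u(T)-u_1\|_{H^k(M)}<\eta .
$$
\end{restatable}

\noindent
The theorem applies for instance to an arbitrarily small cap on a sphere, where most geodesics never meet $\omega$. As far as we know, the conclusion is new in this generality even if $T$ is allowed to be large and to depend on the data. We do not prove exact controllability, and the proof uses the smoothness of $u_0$. For fixed $T$ and $k>d/2$ the conclusion does extend to all $u_0$ in a dense $G_\delta$ subset of $H^k(M)$, since the set of data from which a given open ball can be reached is open.

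\bigskip
\noindent
Theorem \ref{thm_main} is obtained by repeatedly enlarging the set on which the state can be changed at will. A single enlargement is the content of the next theorem, whose proof is completed in subsection \ref{sec_thmTwo}.

\begin{restatable}{thm}{thmTwo} \label{thm_jump}
Let $U\subset M$ be open and $y_0\in M$. Suppose that two geodesic segments, with all four endpoints in $U$, cross orthogonally at $y_0$, and that the first of them passes through $y_0$ only once. Then $y_0$ has a neighbourhood $O$ with the following property. For all $u_0\in C^\infty(M)$, $g\in C_c^\infty(O)$, $k\in\mathbb N$ and $\eta>0$, there are $T<\eta$ and $f\in C_c^\infty((0,T)\times U)$ such that \eqref{eq_NLS} has a smooth solution on $[0,T]$, and
$$
\|u(T)-u_0-g\|_{H^k(M)}<\eta .
$$
\end{restatable}

\noindent
To prove this we emit three pulses of wavelength $h$ from $U$, let them meet near $y_0$, and absorb them when they are back in $U$. Their velocities are three corners of a rectangle whose fourth corner is zero, so the cubic term leaves a non-oscillating wave behind. This resonance is well known for plane waves, see \cite{CKSTT} and, for the creation of the zero mode, \cite{CDS}. Three difficulties appear on a general manifold.

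The first is that the phases cannot be expected to match exactly. We make them match up to a term that is cubic in time. Pulses of amplitude $A$ then create a wave of size $A^3h^{4/3}$, and disturb the existing solution by $A^2h$. With $A=h^{-4/9}$ the first quantity is $1$ and the second is $h^{1/9}$.

The second is that the segments come from Poincar\'e recurrence. They may be long, and the pulses then have caustics. We arrange that all caustics are folds which move with non-zero speed. The motion is what prevents a caustic from leaving a rough trace in the solution. At the folds we use Ludwig's normal form \cite{Lu} together with iterated regularity in the spirit of \cite{MR}. For earlier work on nonlinear waves at caustics see \cite{HK,JMR}.

The third is that the pulses are so large at the folds that Gronwall's inequality does not justify the approximation. We replace it by a normal form, as in \cite{Sh}, and a smoothing estimate of Kato type.

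\medskip
\noindent
The rays and phases are chosen in section \ref{sec_geom}. In section \ref{sec_lin} we solve the linear equation for all the source terms that the nonlinearity can produce. Section \ref{sec_nonlin} contains the approximate solution, its stability and the proof of Theorem \ref{thm_jump}. Theorem \ref{thm_main} is deduced in section \ref{sec_control}.

\section{Three interacting beams} \label{sec_geom}

\noindent
In sections \ref{sec_geom}--\ref{sec_nonlin} we assume the hypotheses of Theorem \ref{thm_jump}. We identify vectors and covectors by the metric. Points of $\R\times M$ are written $z=(s,x)$, and for a covector $(\tau,\xi)$ at such a point we set
$$
p(\tau,\xi):=\tau+\tfrac12|\xi|^2 .
$$

\subsection{The rays}
Given $v_j\in T_{y}M$ and a compact interval $I_j$ with $0$ in its interior, let
$$
\gamma_j(s):=\exp_y(sv_j),\qquad \Gamma_j:=\{(s,\gamma_j(s)) : s\in I_j\},\qquad z_*:=(0,y).
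$$

\begin{lem} \label{lem_rays}
For $y=y_0$ one can choose non-zero vectors with $v_1\perp v_3$ and $v_2=v_1+v_3$, and intervals $I_j$, so that the endpoints of $\gamma_j|_{I_j}$ are in $U$ and $\Gamma_j\cap\Gamma_l=\{z_*\}$ for $j\neq l$.
\end{lem}

\begin{proof}
Let $v_1$ and $e$ be the unit tangents of the two given segments, and let $\gamma_1|_{I_1}$ be the first segment. Put $v_3=te$ and $I_2=I_1$, and let $\gamma_3|_{I_3}$ be the second segment. For small $t>0$ the endpoints of $\gamma_2$ are in $U$.

There is an $s_0>0$, independent of $t\leq1$, such that the three points $\gamma_j(s)$ are distinct for $0<|s|\leq s_0$. For the remaining $s\in I_1$ the point $\gamma_1(s)$ stays away from $y_0$, while $\gamma_2(s)$ is within $O(t)$ of $\gamma_1(s)$, and $\gamma_3(s)$ is within $O(t)$ of $y_0$. So we only have to exclude $\gamma_1(s)=\gamma_2(s)$ with $|s|\geq s_0$.

In that case the curve $c(r):=\exp_{y_0}(s(v_1+re))$, $0\leq r\leq t$, is closed, and hence $c'=O(t)$ in local coordinates. Let $\xi(r)$ be the momentum of the corresponding geodesic at time $s$. The Gauss lemma gives $\xi(r)\cdot c'(r)=sr$, and therefore
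$$
\tfrac12 st^2=\int_0^t(\xi(r)-\xi(0))\cdot c'(r)\,dr=O(t^3).
$$
This is impossible for small $t$.
\end{proof}

\noindent
We identify $T_yM$ with $T_{y_0}M$ by a local orthonormal frame. The conclusions of the lemma then persist for $y$ near $y_0$.

\subsection{The phases}
Let $\phi_j^0$ be a real smooth function near $y$ with $\nabla\phi_j^0(y)=v_j$. Flowing the graph of $d\phi^0_j$ from $s=0$ along the bicharacteristics of $p$ gives a Lagrangian manifold $\Lambda_j\subset\{p=0\}$. We only use it near the central bicharacteristic, which lies above $\Gamma_j$. Let $\Phi_j$ be the primitive of $\tau\,ds+\xi\,dx$ on $\Lambda_j$ that extends $\phi_j^0$.

A point of $\Gamma_j$ is \emph{focal} if the projection $\Lambda_j\to\R\times M$ is singular at the central point above it. Near the other points of $\Gamma_j$ the function $\Phi_j$ defines a smooth function $\phi_j(s,x)$, and $p(d\phi_j)=0$. We write
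$$
\psi:=\phi_1-\phi_2+\phi_3\quad\text{near } z_* .
$$
A function is called \emph{flat} on a set if it vanishes there to infinite order.

\begin{prop} \label{prop_phases}
For $y$ near $y_0$ the functions $\phi_j^0$ can be chosen so that the following holds, with all the objects depending smoothly on $y$.
\begin{enumerate}
\item Each $\Gamma_j$ has finitely many focal points. Near each of them there are real smooth functions $\theta$ and $\rho$, with $\p_s\rho\neq0$, such that locally
$$
\Lambda_j=\{(z,d\theta+\sigma\,d\rho):\sigma^2=\rho(z)\},\qquad \Phi_j=\theta+\tfrac23\sigma^3 .
$$
\item Near $z_*$ there is a smooth function $\rho$, with $\rho(0,\cdot)=0$ and $\p_s\rho\neq0$, such that $\psi-\rho^3$ is flat at $z_*$.
\end{enumerate}
\end{prop}

\begin{proof}
We take $\phi_2^0=\phi_1^0+\phi_3^0$, and choose the Taylor series of $\phi_1^0$ and $\phi_3^0$ in normal coordinates at $y$. With $F:=\la\nabla\phi_1,\nabla\phi_3\ra$, the eikonal equations give
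$$
\psi(0,\cdot)=0,\qquad \p_s\psi=F-\la\nabla\phi_1+\nabla\phi_3,\nabla\psi\ra+\tfrac12|\nabla\psi|^2 .
$$
By Taylor's formula in $s$, part (2) holds provided that
\begin{equation} \label{eq_F}
F(0,\cdot)\text{ and }\p_sF(0,\cdot)\text{ are flat at }y,\qquad \p_s^2F(z_*)\neq0 .
\end{equation}
Note that $\p_sF=-(\nabla^2\phi_1+\nabla^2\phi_3)(\nabla\phi_1,\nabla\phi_3)$.

\medskip
\emph{The quadratic terms.} Let $H_j:=\nabla^2\phi_j^0(y)$. The condition $dF(z_*)=0$ reads
$$
H_1v_3+H_3v_1=0,\qquad \la (H_1+H_3)v_1,v_3\ra=0 .
$$
Let $\cH$ be the vector space of such pairs $(H_1,H_3)$, and put $r:=v_1-v_3$. The value of a symmetric matrix on one vector can be prescribed freely. Hence the linear maps $H_1$, $H_3$ and $H_2=H_1+H_3$ send $\cH$ onto the hyperplanes
\begin{equation} \label{eq_hyper}
\la H_1v_3,r\ra=0,\qquad \la H_3v_1,r\ra=0,\qquad \la H_2v_1,v_3\ra=0 .
\end{equation}

Fix $j$, and let $J_\zeta$ be the Jacobi field along $\gamma_j$ with $J_\zeta(0)=\zeta$ and $J_\zeta'(0)=H_j\zeta$. A time $s$ is focal if $J_\zeta(s)=0$ for some $\zeta\neq0$. We call $H_j$ \emph{good} if $\la H_j\zeta,v_j\ra\neq0$ for every such $\zeta$ and every $s\in I_j$. This is an open condition, and it forces the space of such $\zeta$ to be a line at each focal time. We claim that the good matrices are dense in the hyperplane \eqref{eq_hyper}.

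Write $H_j$ in the splitting $\R v_j\oplus v_j^\perp$, with diagonal blocks $a$ and $H'$ and off-diagonal block $b\in v_j^\perp$. We have
$$
\la J_\zeta,\gamma_j'\ra=\la\zeta,v_j\ra+s\la H_j\zeta,v_j\ra .
$$
So if $H_j$ is not good, there is a non-zero $\zeta\in v_j^\perp$ with $\la b,\zeta\ra=0$, for which the normal Jacobi field with data $(\zeta,H'\zeta)$ has a zero in $I_j$.

For almost every $H'$ the focal times of these normal fields are simple. To see this let $n=d-1$. The data of the normal fields vanishing at time $s$ form a Lagrangian $n$-plane. A two dimensional subspace of it depends on $2(n-2)$ parameters, and lying in the graph of $H'$ imposes $2n-1$ conditions on $H'$. Counting also the parameter $s$, the exceptional $H'$ form a smooth image of codimension at least two. Focal times are isolated, so for the other $H'$ the relevant $\zeta$ lie on finitely many lines, and it is enough to choose $b$ not orthogonal to any of them.

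For $j=2$ the constraint \eqref{eq_hyper} can be solved for $a$, so $b$ is free. For $j=1$ it reads $|v_1|\la b,v_3\ra=\la H'v_3,v_3\ra$. For almost every $H'$ this is an affine hyperplane of vectors $b$ that misses the origin, and so it is not contained in any $\zeta^\perp$. The case $j=3$ is symmetric, and the claim follows. Thus all three $H_j$ are good on an open dense subset of $\cH$.

Next let $X_j:=\p_s+\nabla_{\nabla\phi_j}$. Then $X_j\nabla\phi_j=0$, and so $X_1F=\nabla^2\phi_3(\nabla\phi_1-\nabla\phi_3,\nabla\phi_1)$. The Riccati equation for $\nabla^2\phi_3$ gives, with $R$ the curvature tensor,
\begin{equation} \label{eq_D}
X_3X_1F(z_*)=-\la H_3r,H_3v_1\ra-\la H_1r,H_3v_1+H_3r\ra-\la R(r,v_3)v_3,v_1\ra .
\end{equation}
This equals $\p_s^2F(z_*)$ once the flatness in \eqref{eq_F} holds. Adding $v_1\otimes v_1$ to $H_1$ preserves $\cH$ and changes \eqref{eq_D} by $-|v_1|^2\la H_3v_1,v_1\ra$, which is not identically zero on $\cH$. So \eqref{eq_D} is a non-zero polynomial on $\cH$. We fix $(H_1,H_3)\in\cH$ for which it does not vanish and all $H_j$ are good, first for $y=y_0$ and then by openness for nearby $y$.

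\medskip
\emph{The higher terms.} Adding homogeneous polynomials $\beta_1,\beta_3$ of degree $n\geq3$ to $\phi_1^0,\phi_3^0$ changes $F(0,\cdot)$ and $\p_sF(0,\cdot)$ by
\begin{equation} \label{eq_jets}
\p_{v_3}\beta_1+\p_{v_1}\beta_3+O(|x|^n),\qquad -\p_{v_1}\p_{v_3}(\beta_1+\beta_3)+O(|x|^{n-1}).
\end{equation}
The leading terms can be prescribed arbitrarily. One first solves for $\beta_2:=\beta_1+\beta_3$, and then an equation for $\p_r\beta_1$. By induction on $n$, using fixed linear right inverses, and by Borel's lemma, we obtain \eqref{eq_F} with smooth dependence on $y$.

At $n=3$ we are free to add any pair for which the leading terms of \eqref{eq_jets} vanish. With $\ell$ a linear form, such pairs include
$$
(\ell^3,0)\text{ if }\ell(v_3)=0,\qquad (0,\ell^3)\text{ if }\ell(v_1)=0,\qquad (\ell^3,-\ell^3)\text{ if }\ell(r)=0 .
$$
For each $j$ and each $\zeta\neq0$, the functional $\beta_j(\zeta)$ is therefore non-zero on the space of these pairs.

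Let $s$ be a focal time of $\Gamma_j$, and let $\Psi(x):=\exp_x(s\nabla\phi_j^0(x))$. The kernel of $d\Psi(y)$ is a line $\R\zeta$, and its range is $J_\zeta'(s)^\perp$ by the constancy of Wronskians. Thus $\Psi$, and equivalently the projection of $\Lambda_j$, has a fold if and only if
$$
\la d^2\Psi(\zeta,\zeta),J_\zeta'(s)\ra\neq0 .
$$
Adding a cubic $\beta_j$ changes $d^2\Psi(\zeta,\zeta)$ by $Y(s)$, where $Y$ is the Jacobi field with data $(0,\nabla\p_\zeta^2\beta_j)$, and $\la Y(s),J_\zeta'(s)\ra=-6\beta_j(\zeta)$. So outside finitely many affine hyperplanes of pairs, all focal points are folds. We fix such a pair for $y_0$. The folds persist for nearby $y$, after shortening $I_j$ slightly if an endpoint is focal.

\medskip
\emph{The normal form.} At a fold there are coordinates $(q,\sigma)$ on $\Lambda_j$ and $(q,\rho)$ on $\R\times M$ in which the projection is $\rho=\sigma^2$. Since $\p_\sigma\Phi_j=0$ at $\sigma=0$, Whitney's theorem gives $\Phi_j=\theta(q,\sigma^2)+\sigma^3\vartheta(q,\sigma^2)$. Here $\vartheta\neq0$, because $\Lambda_j$ is immersed in the cotangent bundle. Replacing $\sigma$ by $(3\vartheta/2)^{1/3}\sigma$, and $\rho$ accordingly, gives the formulas in (1). The kernel of the projection is the vertical vector $d\rho$. As $\tau=-\frac12|\nabla\phi_j^0|^2$ is conserved, the component $\p_s\rho$ is a non-zero multiple of $\la H_j\zeta,v_j\ra$, which does not vanish.
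\end{proof}

\noindent
We record some consequences of the normal form. Let $G:=\frac12|\nabla\rho|^2$. Since $p(d\theta\pm\sqrt\rho\,d\rho)=0$, we have
\begin{equation} \label{eq_eik}
\p_s\rho+\la\nabla\theta,\nabla\rho\ra=0,\qquad p(d\theta)+G\rho=0,\qquad\text{where }\rho\geq0 .
\end{equation}
Hence $G>0$, and both left hand sides are flat on $\Gamma_j$. If $\sigma_j(s)$ is the value of $\sigma$ on the central ray, then along this ray
\begin{equation} \label{eq_ray}
\dot\rho=2G\sigma_j,\qquad \dot\sigma_j=G .
\end{equation}

Around each focal point $z=(s_z,x_z)\in\Gamma_j$ we fix a small box $Z_z=I_z\times\Omega_z$ with $\gamma_j(\ov{I_z})\subset\Omega_z$. The closed boxes are disjoint from each other, from the other two arcs and from the ends of $\Gamma_j$. Their size is restricted further in Lemma \ref{lem_kato} and Proposition \ref{prop_stab}, in a way that depends only on the geometry. Finally we fix a small neighbourhood $O$ of $y_0$ in which $y$ varies, and a compact set $K\subset U$ whose interior contains all endpoints of the $\gamma_j$ for $y\in\ov O$.

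\section{The linear equation} \label{sec_lin}

\noindent
Let $h\to0$ and $\delta:=h^{\veps}$, where $\veps>0$ is small. In the time variable $s=t/h$ equation \eqref{eq_NLS} becomes
\begin{equation} \label{eq_scaled}
Lu=\kappa h|u|^2u+hf,\qquad L:=i\p_s+\tfrac h2\Delta .
\end{equation}
We write $E(s):=e^{ish\Delta/2}$. The notation $w\equiv w'$ means that $w-w'$ is $O(h^\infty)$ with all its derivatives.

The exponent $C$ in a factor $\delta^{-C}$ will depend only on the data of section \ref{sec_geom}. In particular it does not depend on $\veps$, so any positive power of $h$ absorbs such a factor when $\veps$ is small. The constants implied by $\lesssim$ may depend on $\veps$ and on the number of derivatives taken, but not on $h$ or $y$.

\subsection{Classes of oscillating functions}
By a partition of unity we write
\begin{equation} \label{eq_cells}
g=\sum_{\ell=1}^{N_h}g_\ell,\qquad N_h\lesssim\delta^{-d},\qquad \supp g_\ell\subset B(y_\ell,\delta),\qquad |(\delta\p)^\beta g_\ell|\lesssim1,
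\end{equation}
with $y_\ell\in O$. The pieces will be created one after the other. Choose $S$ with $I_j\subset(-S,S)$, and let $\cI=[s_{\rm in},s_{\rm fin}]$ consist of $N_h$ consecutive slots of length $2S$. In slot number $\ell$ we use the configuration of section \ref{sec_geom} with $y=y_\ell$, and measure $s$ from the middle of the slot.

Let $\cB$ be the class of $h$-dependent functions on $\cI\times M$ with $|(\delta\p)^\beta w|\lesssim1$ for all $\beta$. Here and below $\p$ includes $\p_s$.

The other classes consist of functions concentrated at a set $\Gamma$, which is an arc or a point. Given a real one-form $\alpha$ near $\Gamma$ and a family $\cX$ of vector fields, put $\nabla^\alpha_X:=X-i\alpha(X)/h$. The \emph{test operators} are
\begin{equation} \label{eq_test}
\delta\nabla^\alpha_X\quad(X\in\cX),\qquad \delta^{-1}h\nabla^\alpha_Y\quad(Y\text{ arbitrary}),\qquad \delta^{-1}b\quad(b|_\Gamma=0),
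\end{equation}
where $X$, $Y$ and $b$ are smooth and independent of $h$. A smooth function $w$ belongs to the class with weight $\mu$ if it is supported in a fixed compact subset of the given neighbourhood of $\Gamma$, and $|Ww|\lesssim\mu$ for every finite product $W$ of test operators. For $n,l\in\Z$ we use the following three cases.
\begin{itemize}
\item $R_j^n$: the set $\Gamma$ is $\Gamma_j$ without its focal points and endpoints, $\alpha=n\,d\phi_j$, the family $\cX$ contains all vector fields, and $\mu=1$.
\item $F_z^n(\mu)$, for a focal point $z\in\Gamma_j$: the neighbourhood is $Z_z$, $\Gamma=\Gamma_j\cap Z_z$, $\alpha=n(d\theta+\sigma_j(s)d\rho)$ and $\cX=\{X:X\rho=0\}$. The weight is one of $1,m,m^2,m^3$, where
$$
m:=(|\rho|+h^{2/3})^{-1/4},\qquad 1\lesssim m\leq h^{-1/6}.
$$
\item $J^{n,l}$: here $\Gamma=\{z_*\}$, $\alpha=n\,d\phi_1+l\,d\phi_3$, $\cX=\{X:X\rho=0\}$ and $\mu=1$.
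\end{itemize}
We also let $\cA\subset J^{0,0}$ be the class with $\Gamma=\{z_*\}$, $\alpha=0$, $\mu=1$ and all vector fields. The same symbols denote sums over the slots of such functions, with uniform bounds.

Modulo $\equiv$, a function in one of these classes can be cut off to any neighbourhood of $\Gamma$, and its product with a function that is flat on $\Gamma$ vanishes. The following rules come from the Leibniz formula.
\begin{enumerate}
\item[(a)] All classes are modules over $\cB$, and $R_j^0\subset\cB$. Conjugation changes the signs of the indices. In a product of functions of the same type the indices add and the weights multiply.
\item[(b)] An element of $R_j^n$ supported in $Z_z$ lies in $F_z^n(1)$, since $d\phi_j-d\theta-\sigma_jd\rho$ is a multiple of $d\rho$ that vanishes on $\Gamma_j$.
\item[(c)] On $J^{n,l}$, multiplication by $e^{i\psi/h}$ agrees modulo $\equiv$ with multiplication by $e^{i\rho^3/h}$, and it maps $J^{n,l}$ onto itself. So in products with these classes, $R_1^n$, $R_2^n$ and $R_3^n$ count with the indices $(n,0)$, $(n,n)$ and $(0,n)$.
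\item[(d)] For $j\neq l$ we have $R_j^0R_l^0\subset\cA$ modulo $\equiv$, because the arcs meet only at $z_*$ and are not tangent there. Products of functions concentrated at disjoint sets are $\equiv0$.
\end{enumerate}

\subsection{Transport equations}
In the next three lemmas each step of an iteration improves the error by a positive power of $h$. The resulting series are summed asymptotically by Borel's lemma.

\begin{lem} \label{lem_easy}
\begin{enumerate}
\item Let $f$ lie in $R_j^n$ or $F_z^n(\mu)$ with $n\notin\{0,1\}$, or in $J^{n,l}$ with $(n,l)\notin\{0,1\}^2$. Then $Lw\equiv f$ for some $w$ such that $h^{-1}w$ is in the same class.
\item If $f\in\cB$, then $Lw\equiv f$ for some $w\in\delta^{-d}\cB$ with $w(s_{\rm in})=0$.
\item Let $f\in R_j^1$ be supported along one component of the non-focal part of $\Gamma_j$, and let $I'$ be an open time interval of this component that comes after $\supp f$. Then $Lw\equiv f-f'$, with $w,f'\in R_j^1$ and $f'$ supported in $I'$.
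\end{enumerate}
\end{lem}

\begin{proof}
(1) On $\Gamma$ the value of $p(\alpha)$ is $\frac12n(n-1)|v_j|^2$, or $\frac12n(n-1)|v_1|^2+\frac12l(l-1)|v_3|^2$ in the last case. It is therefore positive. The operator $hL+p(\alpha)$ maps the class to $\delta$ times itself, so we iterate the choice $w=-hf/p(\alpha)$.

(2) Take $w=-i\int_{s_{\rm in}}^sf$. The error lies in $h\delta^{-d-2}\cB$.

(3) If $p(d\phi)=0$, then
\begin{equation} \label{eq_conj}
e^{-i\phi/h}Le^{i\phi/h}=iT_\phi+\tfrac i2\Delta\phi+\tfrac h2\Delta,\qquad T_\phi:=\p_s+\nabla\phi\cdot\nabla .
\end{equation}
The arc $\Gamma_j$ is an integral curve of $T_{\phi_j}$. So solving the transport equation forward in time preserves the bounds of $R_j^0$, and the last term gains $h\delta^{-2}$. We then cut off the solution in $I'$.
\end{proof}

\noindent
The classes $F$ and $J$ allow rapid variation in $\rho$. A ray that crosses the level sets of $\rho$ averages this out.

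\begin{lem} \label{lem_cross}
In each of the following cases $Lw\equiv f-f'$, where $w$ is in the class of $f$ with weight $1$, and $w,f'$ are supported close to $\supp f$.
\begin{enumerate}
\item $f\in F_z^0(m^3)$ or $f\in J^{0,0}$, and $f'\in\delta^{-1}\cB$.
\item $f\in J^{1,0}$, $J^{1,1}$ or $J^{0,1}$, and $f'\in\delta^{-1}R_j^1$ with $j=1,2$ or $3$ respectively.
\item $f\in F_z^1(1)$ is supported away from $s=s_z$, and $f'\in\delta^{-1}R_j^1$, where $z\in\Gamma_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\phi=0$ in the first case and $\phi=\phi_j$ in the others. As in (b) and (c), we may replace $\alpha$ by $d\phi$. We have $T_\phi\rho\neq0$ by Proposition \ref{prop_phases} and \eqref{eq_ray}. After a partition of unity we can use coordinates $(q,\rho)$ with $T_\phi q=0$. Conjugating as in \eqref{eq_conj} and dividing by $iT_\phi\rho$, we are left with $\alpha=0$ and an operator $\p_\rho+D$. Here $D$ is a smooth function plus $h$ times a second order differential operator.

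Take $\chi\in C_c^\infty(-1,1)$ with integral one, and put
$$
\chi_\delta(\rho):=\delta^{-1}\chi(\rho/\delta),\qquad \Theta(\rho):=1_{\rho>0}-\int_{-\infty}^\rho\chi_\delta .
$$
The function $\Theta$ is bounded and supported in $[-\delta,\delta]$. With convolution in $\rho$,
\begin{equation} \label{eq_step}
(\p_\rho+D)(\Theta*f)=f-\chi_\delta*f+D(\Theta*f).
\end{equation}
The convolutions commute with derivatives and move points by at most $\delta$, and the weight has integral $O(\delta^{1/4})$ over an interval of length $2\delta$. So $\delta^{-1/4}\Theta*f$ is in the class with weight $1$. The function $\delta\,\chi_\delta*f$ satisfies these bounds also with the test operator $\delta\p_\rho$ included, as required of $\delta f'$.

Up to smooth factors the terms of $D(\Theta*f)$ are
\begin{equation} \label{eq_terms}
\Theta*f,\qquad h\p_q^\beta\Theta*f\quad(|\beta|\leq2),\qquad h\p^\beta(f-\chi_\delta*f)\quad(|\beta|\leq1).
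\end{equation}
All of them lie in $\delta^{1/4}$ times the class of $f$, so we can iterate. Each step enlarges the support by at most $\delta$.
\end{proof}

\noindent
For the source produced by the rectangle there is an additional gain. Let $c_0:=\int_\R e^{it^3}dt>0$.

\begin{lem} \label{lem_osc}
Let $f=e^{i\psi/h}a$, where $a\in\cA$ equals $a_\ell$ in slot $\ell$. Then $Lw\equiv f$ for some $w\in h^{1/3}\delta^{-C}(J^{0,0}+\cB)$ with $w(s_{\rm in})=0$, and
$$
w(s_{\rm fin})=-ic_0h^{1/3}\sum_\ell\frac{a_\ell}{|\p_s\rho|}\Big|_{s=0}+O_{H^k}(h^{2/3}\delta^{-C-k}).
$$
\end{lem}

\begin{proof}
We replace $\psi$ by $\rho^3$ and use \eqref{eq_step} with $q=x$. The test operators of $J^{0,0}$ preserve $e^{i\rho^3/h}\cA$. So \eqref{eq_vdc} gives $\Theta*f\in h^{1/3}J^{0,0}$ and $\chi_\delta*f\in h^{1/3}\delta^{-1}\cA$. By \eqref{eq_terms},
$$
D(\Theta*f)\in\delta\, e^{i\rho^3/h}\cA+h^{1/3}J^{0,0}.
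$$
We iterate on the first part. The remaining source lies in $h^{1/3}\delta^{-1}J^{0,0}$, and is removed by Lemma \ref{lem_cross}(1) and Lemma \ref{lem_easy}(2).

Integration of the equation gives
$$
iw(s_{\rm fin})\equiv\int_\cI f\,ds-\tfrac h2\Delta\int_\cI w\,ds .
$$
Near each $z_*$ we use $\rho$ as the variable of integration. The $x$-derivatives at fixed $\rho$ belong to $\cX$, so the last term is $O_{H^k}(h\delta^{-C-k})$. For the first term we use that
$$
\int e^{i\rho^3/h}\tilde a(x,\rho)\,d\rho=c_0h^{1/3}\tilde a(x,0)+O(h^{2/3}\delta^{-1}),\qquad \tilde a\in\cA,
$$
which also holds after applying $(\delta\p_x)^\beta$. It follows from the second bound in \eqref{eq_vdc}, applied after subtracting $\tilde a(x,0)$ times a cutoff in $\rho/\delta$.
\end{proof}

\subsection{Passing through a fold}
The rays near the central ray have at most quadratic contact with the caustic. This gives the following smoothing estimate.

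\begin{lem} \label{lem_kato}
Let $z\in\Gamma_j$ be focal, and let $Z_z$ be small. There is a self-adjoint compactly microlocalized operator $\Pi$, equal to the identity microlocally near $(x_z,\gamma_j'(s_z))$, such that $\cT u:=mE(s-s_z)\Pi u$ satisfies
$$
\|\cT\|_{L^2(M)\to L^2(Z_z)}\lesssim h^{-1/24}\delta^{-1}.
$$
The operator obtained by restricting the kernel of $\cT\cT^*$ to $s'<s$ has norm $O(h^{-1/12}\delta^{-3})$.
\end{lem}

\begin{proof}
By \eqref{eq_ray}, $\ddot\rho=2G^2>0$ at $z$. Choose $\Pi$ and $I_z$ so that $\ddot\rho\geq c>0$ on $I_z$ along all geodesics whose data at time $s_z$ lie near the microsupport of $\Pi$. Such a geodesic spends a time $O(r^{1/2})$ in the set $\{|\rho|\lesssim r\}$.

Let $r\geq h^{1/2}\delta^{-1}$, and expand $\Pi u$ in coherent states as in subsection \ref{sec_semi}. Up to $O(h^\infty)$, only those states whose centre at time $s$ lies in $\{|\rho|\lesssim r\}$ contribute on $\{|\rho|\leq r\}$. Using the $L^2$ bound for superpositions, and then integrating in $s$, we get
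$$
\|E(s-s_z)\Pi u\|^2_{L^2(Z_z\cap\{|\rho|\leq r\})}\lesssim r^{1/2}\|u\|^2_{L^2}.
$$
Each dyadic layer $|\rho|\sim r\geq h^{1/2}\delta^{-1}$ thus contributes $O(1)$ to $\|\cT\|^2$. On the remaining set $m^2\leq h^{-1/3}$, and its contribution is $O(h^{-1/3+1/4}\delta^{-1/2})$. This proves the first claim.

For the second we decompose the triangle $s'<s$ dyadically. Each generation consists of rectangles with disjoint projections, and has norm at most $\|\cT\|^2$. After $O(|\log h|)$ generations we are left with diagonal blocks of length $h$, which have norm $O(h\sup m^2)$.
\end{proof}

\noindent
Let $\hat F_z$ be the class of those $w\in F_z^1(m)$ for which in addition
\begin{equation} \label{eq_hat}
|(h\p)^\beta(e^{-i\theta/h}w)|\lesssim m^{-1},\qquad |\beta|=1,2 .
\end{equation}

\begin{lem} \label{lem_fold}
Let $z\in\Gamma_j$ be focal. Put $\lambda=1$ if $f\in F_z^1(1)$, and $\lambda=h^{-1/24}$ if $f\in F_z^1(m^3)$. Then
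$$
Lw\equiv f-f',\qquad w\in\lambda\delta^{-C}\hat F_z,\qquad f'\in\lambda\delta^{-C}R_j^1,
$$
with $f'$ supported in $s>s_z$.
\end{lem}

\begin{proof}
Let $w$ be the exact solution of $Lw=f$ on $I_z\times M$ that vanishes before $\supp f$. The last two kinds of test operators show that $f(s)$ is microlocalized at the point $(\gamma_j(s),\gamma_j'(s))$. By Egorov's theorem so is $w(s)$, and modulo $\equiv$ we may cut off $w$ inside $\Omega_z$. Let $\cD$ be the algebra generated by the operators $h\p$ and by functions that are bounded in $C^\infty$. The microlocalization and the equation give $\|Bw(s)\|_{L^2}\lesssim h^{-1}$ for every $B\in\cD$.

\medskip
\emph{Commutators.} It is enough to consider a finite generating set of test operators $W_i$, in which those of the first kind are $\delta\nabla^\alpha_{\p_q}$ for coordinates $(q,\rho)$. We have $[W_i,\cD]\subset\cD$. We claim that
\begin{equation} \label{eq_comm}
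[G^{-1}L,W_i]\in\cD+\sum_l\cD W_l .
\end{equation}
For $W_i$ of the last two kinds only such $W_l$ occur. For the first kind there are additional terms whose coefficients are flat on $\Gamma$.

Indeed, an operator of the last two kinds is $\delta^{-1}B$, where the symbol of $B\in\cD$ vanishes on the central bicharacteristic. Its Poisson bracket with $G^{-1}p$ also vanishes there. The bracket is polynomial in $(\tau,\xi)$, and so it is a combination of functions vanishing on $\Gamma$ and of the components of $(\tau,\xi)-\alpha$. The lower order terms lie in $h\delta^{-1}\cD$. For the first kind we use that, by \eqref{eq_eik},
\begin{equation} \label{eq_airy}
e^{-i\theta/h}G^{-1}Le^{i\theta/h}=h^{-1}(h^2\p_\rho^2+\rho)+\sum_{l=1}^dB_l\p_{q_l}+B_0,\qquad B_l\in\cD,
\end{equation}
up to terms with flat coefficients. The first term commutes with $\p_q$, and \eqref{eq_comm} follows.

\medskip
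\emph{The $L^2$ bounds.} Let $\mathbf w$ be the vector of all $Ww$, where $W$ is a product of at most $N$ test operators. To begin with we use only the last two kinds. Then \eqref{eq_comm} gives a system
$$
L\mathbf w\equiv B\mathbf w+\mathbf f,
$$
where $B$ has entries in $\cD$, and $\mathbf f$ has entries in the class of $f$. We use the system itself to eliminate $h\p_s$ from $B$. Each substitution either lowers the order in $h\p_s$ or gains a factor $h$. So up to an error that is $O(1)$ in $L^2$, we may assume that $B$ contains only derivatives in $x$. By the microlocalization we then have $\|B\mathbf w(s)\|_{L^2}\lesssim\|\mathbf w(s)\|_{L^2}+1$. Duhamel's formula and Gronwall's inequality give
$$
\sup_s\|\mathbf w(s)\|_{L^2}\lesssim1+\sup_s\Big\|\int_{s'<s}E(s_z-s')\mathbf f(s')\,ds'\Big\|_{L^2}.
$$
For the weight $1$ the right hand side is bounded. For the weight $m^3$ we may insert $\Pi$ in front of the integral, which then equals $\cT^*(1_{s'<s}\,m^{-1}\mathbf f)$. As $\|m^2\|_{L^2(Z_z)}\lesssim|\log h|^{1/2}$, we obtain in both cases
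\begin{equation} \label{eq_L2}
\sup_s\|Ww(s)\|_{L^2}\lesssim\lambda\delta^{-2}.
\end{equation}
This shows that a flat function times any derivative of $w$ is $\equiv0$. We can therefore discard the flat terms and repeat the argument with all three kinds of test operators. So \eqref{eq_L2} holds for every product $W$.

\medskip
\emph{Pointwise bounds.} Let $\chi\in C_c^\infty(I_z)$, and let $\tilde w:=e^{-i\theta/h}W(\chi w)$. By \eqref{eq_comm} and \eqref{eq_airy},
\begin{equation} \label{eq_ode}
(h^2\p_\rho^2+\rho)\tilde w\equiv h(f_1+f_2).
\end{equation}
Here $|f_1|\lesssim m^3$, and $\delta e^{i\theta/h}f_2$ is a sum of products of test operators applied to $w$, with smooth coefficients of compact support. By \eqref{eq_L2} and the Sobolev inequality in $q$ at scale $\delta$, we have $\sup_q\|f_2(q,\cdot)\|_{L^2}\lesssim\lambda\delta^{-3-d/2}$. Since $\int m^2d\rho\lesssim1$ and $\int m^4d\rho\lesssim|\log h|$, the Airy estimate \eqref{eq_green} gives $|\tilde w|\lesssim\lambda\delta^{-C}m$. Thus $\chi w\in\lambda\delta^{-C}F_z^1(m)$ for every such $\chi$.

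Now let $W=1$, and omit the factor $\lambda\delta^{-C}$. Equation \eqref{eq_ode} gives
$$
|h^2\p_\rho^2\tilde w|\lesssim|\rho|m+hm^3+h\delta^{-1}m\lesssim m^{-3}.
$$
On a $\rho$-interval of length $hm^2$ the weight $m$ varies by a bounded factor. Interpolation on such intervals gives $|h\p_\rho\tilde w|\lesssim m^{-1}$. The derivatives that involve $h\p_q$ are $O(h\delta^{-1}m)$, which is smaller. This proves \eqref{eq_hat}.

Finally take $\chi=1$ on an interval that contains $s_z$ and the times of $\supp f$ in its interior. Then $L(\chi w)\equiv f+i\chi'w$. The last term is supported in $s>s_z$, where $m\lesssim1$ near $\Gamma_j$. We apply Lemma \ref{lem_cross}(3) to it. The resulting correction satisfies \eqref{eq_hat}, again because $m\lesssim 1$ there.
\end{proof}

\subsection{Global solvability}
We collect the pulses in one class $\cP$, and all possible terms in a larger class $\cQ$. They consist of the finite sums
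$$
\cP:=\sum R_j^1+\sum\hat F_z,\qquad \cQ:=\cB+\sum R_j^n+\sum F_z^n(m)+\sum J^{n,l}.
$$
The source classes $\cP'$ and $\cQ'$ are obtained by replacing $\hat F_z$ by $F_z^1(m^3)$, and $F_z^n(m)$ by $F_z^n(m^3)$. We write $w\equiv_Kw'$ if $w-w'$ is the sum of a smooth function supported in $\cI\times K$ and a function that is $\equiv0$.

\begin{prop} \label{prop_solve}
If $f\in\cP'$, then $Lw\equiv_Kf$ for some $w\in h^{-1/24}\delta^{-C}\cP$. If $f\in\cQ'$, the same holds with $w\in h^{-1/24}\delta^{-C}\cQ$. In both cases $w(s_{\rm in})=0$.
\end{prop}

\begin{proof}
A source in $R_j^1$ is moved by Lemma \ref{lem_easy}(3) into the next box $Z_z$. There it lies in $F_z^1(1)$, and Lemma \ref{lem_fold} with $\lambda=1$ moves it past the fold. After finitely many steps it is supported near the end of $\Gamma_j$, and thus in $\cI\times K$. The total loss is $\delta^{-C}$. For a source in $F_z^1(m^3)$ we begin with the other case of Lemma \ref{lem_fold}, so the loss $h^{-1/24}$ occurs only once. All the remaining sources are solved, or reduced to $R_j^1$ or $\cB$, by Lemmas \ref{lem_easy} and \ref{lem_cross}.
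\end{proof}

\noindent
The same procedure gives free pulses. In each slot, prescribe an amplitude at $s=0$ that is supported in $B(y_\ell,2\delta)$ and has bounded $\delta\p$-derivatives. Solve the transport equations of \eqref{eq_conj} near $s=0$ and cut off in time. Then move the later error forward and the earlier error backward, using that the lemmas are symmetric under time reversal. This gives $b_j$, concentrated at $\Gamma_j$, with
\begin{equation} \label{eq_beams}
b_j\in\delta^{-C}\cP,\qquad Lb_j\equiv_K0,\qquad b_j=e^{i\phi_j/h}a_j\ \text{ near } z_*,
\end{equation}
where $a_j\in R_j^0$ has the prescribed value at $s=0$.

\section{The nonlinear equation} \label{sec_nonlin}

\noindent
We now set
$$
A:=h^{-4/9},\qquad c:=\tfrac1{40},\qquad \cU:=A\cP+h^{-c}\cQ,\qquad \cN(u):=|u|^2u .
$$
Note that $hA^2=h^{1/9}$, that $hA^3=h^{-1/3}$, and that $\frac19-\frac1{24}=\frac5{72}>c$. Only the part in $\cB$ of an element of $\cU$ is non-zero at the final time, so
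\begin{equation} \label{eq_end}
\|w(s_{\rm fin})\|_{H^k}\lesssim h^{-c}\delta^{-k},\qquad w\in\cU .
\end{equation}
Moreover $|\p^\beta w|\lesssim h^{-|\beta|-1}$ for $w\in\delta^{-C}\cU$.

\subsection{An approximate solution}

\begin{prop} \label{prop_approx}
Fix $k$, and let $\veps$ be small depending on $k$. For every $N$ there is a $u^{\rm a}\in\delta^{-C}\cU$, with $C$ independent of $N$, such that
$$
u^{\rm a}(s_{\rm in})=u_0,\qquad \|u^{\rm a}(s_{\rm fin})-u_0-g\|_{H^k}\to0\quad\text{as }h\to0,
$$
and such that $Lu^{\rm a}-\kappa h\cN(u^{\rm a})$ is $O(h^N)$ in $C^k$ outside $\cI\times K$.
\end{prop}

\begin{proof}
We first show that for $w_1,w_2,w_3\in\cU$ one can solve
\begin{equation} \label{eq_tri}
Lw\equiv_Kh\,w_1\ov{w_2}w_3,\qquad w\in h^c\delta^{-C}\cU,\qquad w(s_{\rm in})=0 .
\end{equation}
By the rules (a)--(d) we have $\cQ\ov\cQ\cQ\subset\cQ'$ modulo $\equiv$. So the terms with at least one factor from $h^{-c}\cQ$ lie in $h^{1/9-c}\cQ'$, and Proposition \ref{prop_solve} gives a solution in $h^{5/72}\delta^{-C}\cU$.

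Consider next three factors from $A\cP$, concentrated at the arcs with numbers $j_1,j_2,j_3$. There are three cases.
\begin{itemize}
\item If $j_2\in\{j_1,j_3\}$, the source lies in $h^{1/9}A\cP'$. The solution is again in $h^{5/72}\delta^{-C}\cU$.
\item If $j_2=2$ and $\{j_1,j_3\}=\{1,3\}$, the source lies in $h^{-1/3}e^{i\psi/h}\cA$. Lemma \ref{lem_osc} gives a solution in $\delta^{-C}\cQ\subset h^c\delta^{-C}\cU$.
\item Otherwise the source lies in $h^{-1/3}J^{n,l}$, where $n$ or $l$ equals $2$ or $-1$. Lemma \ref{lem_easy}(1) gives a solution in $h^{2/3}\cQ$.
\end{itemize}
This proves \eqref{eq_tri}. Apart from the second case, the gain is in fact $h^{5/72}\delta^{-C}$.

Choose the pulses \eqref{eq_beams} so that, at $s=0$ in slot $\ell$,
$$
a_1=a_2=1\ \text{ on }\supp g_\ell,\qquad a_3=\frac{i|\p_s\rho|}{2\kappa c_0}\,g_\ell .
$$
Let $u^{(0)}:=u_0+A(b_1+b_2+b_3)$. Define $u^{(n)}:=u^{(n-1)}+w^{(n)}$ by solving
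\begin{align*}
Lw^{(1)}&\equiv_K\kappa h\cN(u^{(0)})-\tfrac h2\Delta u_0,\\
Lw^{(n+1)}&\equiv_K\kappa h\big(\cN(u^{(n)})-\cN(u^{(n-1)})\big),
\end{align*}
with \eqref{eq_tri} and Lemma \ref{lem_easy}(2). For small $\veps$, independent of $n$, induction gives $w^{(n)}\in h^{3cn/4}\cU$ and $u^{(n)}\in\delta^{-C}\cU$. We have $Lu^{(n)}\equiv_K\kappa h\cN(u^{(n-1)})$, so $u^{\rm a}:=u^{(n)}$ has the required residual when $n$ is large.

It remains to find the final value. By \eqref{eq_end}, the terms $w^{(n)}$ with $n\geq2$ contribute $O(h^{c/2}\delta^{-k})$ in $H^k$. The parts of $w^{(1)}$ contribute $O(h^{5/72-c}\delta^{-C-k})$, except for the part with the source
$$
2\kappa h^{-1/3}e^{i\psi/h}a_1\ov{a_2}a_3 .
$$
By Lemma \ref{lem_osc} this part contributes $\sum_\ell g_\ell+O(h^{1/3}\delta^{-C-k})$. All the errors tend to zero if $\veps$ is small.
\end{proof}

\subsection{Stability}
At the folds $h|u^{\rm a}|^2$ can be of size $h^{-2/9}$, so Gronwall's inequality would lose more than any power of $h$. The linearized equation is nevertheless stable.

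\begin{prop} \label{prop_stab}
Let $u^{\rm a}\in\delta^{-C}\cU$, and let $\veps$ and $h$ be small. If $e$ is a smooth solution of
\begin{equation} \label{eq_linz}
Le=\kappa h\big(2|u^{\rm a}|^2e+(u^{\rm a})^2\ov e\big)+r,\qquad e(s_{\rm in})=0,
\end{equation}
on an initial subinterval of $\cI$, then $\|e\|_{L^\infty L^2}\lesssim\|r\|_{L^1L^2}$ on that interval.
\end{prop}

\begin{proof}
Put $\cE:=\|e\|_{L^\infty L^2}+\|r\|_{L^1L^2}$ and $\lambda:=h^{1/9}\delta^{-C}$. Write $u^{\rm a}=A\sum_zw_z+u'$, where $w_z\in\delta^{-C}\hat F_z$ and the sum is over the $O(\delta^{-d})$ focal points of all the slots. We have $h^{-c}m^2\leq A$, and the elements of $R_j^1$ are supported away from the focal points. Hence $|u'|+|w_zu'|\lesssim A\delta^{-C}$. The equation thus takes the form
$$
Le=\sum_z\big(V_ze+e^{2i\theta/h}Q_z\ov e\big)+r_1,\qquad \|r_1\|_{L^1L^2}\lesssim\|r\|_{L^1L^2}+\lambda\cE,
$$
with $V_z:=2\kappa hA^2|w_z|^2$ and $Q_z:=\kappa hA^2(e^{-i\theta/h}w_z)^2$. By \eqref{eq_hat},
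\begin{equation} \label{eq_VQ}
|V_z|+|Q_z|\lesssim\lambda m^2,\qquad |(h\p)^\beta V_z|+|(h\p)^\beta Q_z|\lesssim\lambda\quad(|\beta|=1,2).
\end{equation}

Fix $z$, extend $\theta$ smoothly to $\ov{I_z}\times M$, and put $\tilde e:=e^{-i\theta/h}e$. Let $(a,b):=\int_Mab$ be the bilinear pairing. We claim that for every interval $I\subset I_z$ on which $e$ is defined,
\begin{equation} \label{eq_claim}
\Big|\int_I(\ov{Q_z}\tilde e,\tilde e)\,ds\Big|\lesssim h^{1/36}\delta^{-C}\cE^2 .
\end{equation}
The $V_z$ are real, so they do not appear in $\p_s\|e\|^2_{L^2}$. Summing \eqref{eq_claim} over $z$ therefore gives
$$
\|e\|_{L^\infty L^2}^2\lesssim h^{1/36}\delta^{-C}\cE^2+\cE\|r\|_{L^1L^2},
$$
which implies the proposition. It remains to prove \eqref{eq_claim}, and we drop the index $z$ from $V$ and $Q$.

Let $\Pi_0:=\chi(-h^2\Delta)$, where $\chi\in C_c^\infty(-1,2\nu)$ is real and equal to $1$ on $[0,\nu]$. Let $\chi_0(x)$ be a real cutoff equal to $1$ on $\Omega_z$, such that $\ov{I_z}\times\supp\chi_0$ meets no other closed box. At $z$ we have $d_x\theta=\gamma_j'(s_z)$ and $p(d\theta)=0$. We choose first $\nu$, and then $Z_z$ and $\supp\chi_0$, so small that two conditions hold. The first is that $|p(d\theta)|\leq\nu/4$ on $I_z\times\supp\chi_0$. The second is that the geodesic flow from any time $s\in \ov{I_z}$ to $s_z$ takes the set
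$$
\{x\in\supp\chi_0,\ |\xi-d_x\theta|^2\leq2\nu\}
$$
into the open set where the operator $\Pi$ of Lemma \ref{lem_kato} is microlocally the identity.

\medskip
\emph{Non-resonant frequencies.} We have $ih\p_s\tilde e=P\tilde e+hn$, where
$$
P:=-\tfrac{h^2}2\Delta-ih\nabla\theta\cdot\nabla-\tfrac{ih}2\Delta\theta+p(d\theta),\qquad \|n\|_{L^1(I;L^2)}\lesssim\lambda h^{-1/3}\cE .
$$
The transpose of $P$ satisfies $P+P^t=-h^2\Delta+2p(d\theta)$. Let $B$ be a quantization of the symbol of order $-2$
$$
\chi_0(x)\,\frac{1-\chi(|\xi|^2)^2}{|\xi|^2+2p(d\theta)} .
$$
Then $BP+P^tB=\chi_0(1-\Pi_0^2)+O_{L^2\to L^2}(h)$, and
\begin{align*}
ih\p_s(\ov QB\tilde e,\tilde e)={}&\big(\ov Q(BP+P^tB)\tilde e,\tilde e\big)+\big(([P^t,\ov Q]B+ih\p_s(\ov QB))\tilde e,\tilde e\big)\\
&+h(\ov QBn,\tilde e)+h(\ov QB\tilde e,n).
\end{align*}
We integrate this over $I$. By \eqref{eq_VQ} and $h\sup|Q|\lesssim\lambda h^{2/3}$, all terms except the first on the right are $O(\lambda\cE^2)$. Also $[\Pi_0,\ov Q]=O(\lambda)$ by \eqref{eq_lip}, and $\Pi_0^t=\Pi_0$. With $e':=e^{i\theta/h}\chi_0\Pi_0\tilde e$ we conclude that
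\begin{equation} \label{eq_nf}
\Big|\int_I(\ov Q\tilde e,\tilde e)\,ds\Big|\lesssim\lambda\cE^2+\lambda\|me'\|^2_{L^2(I\times\Omega_z)} .
\end{equation}

\medskip
\emph{Resonant frequencies.} The operator $\Pi_0$ commutes with complex conjugation. Its commutators with $V$ and $Q$ are $O(\lambda)$, and $[P,\chi_0\Pi_0]=O(h)$. The other folds contribute $O(h^\infty)$, by pseudolocality. Hence
$$
Le'=Ve'+e^{2i\theta/h}Q\ov{e'}+r_2,\qquad \|r_2\|_{L^1(I;L^2)}\lesssim\cE .
$$
By Egorov's theorem $e'(s)=E(s-s_z)\Pi^2E(s_z-s)e'(s)+O_{L^2}(h^\infty\cE)$. We insert Duhamel's formula for $e'$ on the right, and use both parts of Lemma \ref{lem_kato} together with \eqref{eq_VQ}. This gives
$$
\|me'\|_{L^2(I\times\Omega_z)}\lesssim h^{-1/24}\delta^{-1}\cE+h^{-1/12}\delta^{-3}\lambda\,\|me'\|_{L^2(I\times\Omega_z)} .
$$
Since $\frac19-\frac1{12}=\frac1{36}>0$, the last term can be absorbed. Now \eqref{eq_nf} gives \eqref{eq_claim}.
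\end{proof}

\subsection{Proof of Theorem \ref{thm_jump}} \label{sec_thmTwo}
We can now pass from the approximate solution to an exact one. Let us recall what is to be shown.

\thmTwo*

\begin{proof}
We may assume that $k>d/2$ is even. Fix $\veps$ so that Propositions \ref{prop_approx} and \ref{prop_stab} apply, and let $u^{\rm a}$ be given by the first of them.

If $e$ solves \eqref{eq_linz}, then $\Delta^{k/2}e$ solves the same equation with a source of norm
$$
O\big(\|r\|_{L^1H^k}+h^{-k-2}\|e\|_{L^\infty H^{k-1}}\big)
$$
in $L^1L^2$. We apply Proposition \ref{prop_stab} to $e$ and to $\Delta^{k/2}e$, and interpolate $H^{k-1}$ between $L^2$ and $H^k$. This gives
\begin{equation} \label{eq_Hk}
\|e\|_{L^\infty H^k}\lesssim h^{-C_k}\|r\|_{L^1H^k},
\end{equation}
where $C_k$ does not depend on $N$.

Let $\chi\in C_c^\infty(U)$ equal $1$ near $K$. Define the control by $hf:=\chi\,(Lu^{\rm a}-\kappa h\cN(u^{\rm a}))$, and let $u$ be the maximal solution of \eqref{eq_scaled} with $u(s_{\rm in})=u_0$. The difference $e:=u-u^{\rm a}$ solves \eqref{eq_linz} with
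$$
r=\kappa h\big(2|e|^2u^{\rm a}+e^2\ov{u^{\rm a}}+|e|^2e\big)+O_{H^k}(h^N).
$$
As long as $\|e\|_{L^\infty H^k}\leq1$, the estimate \eqref{eq_Hk} gives
$$
\|e\|_{L^\infty H^k}\lesssim h^{-C_k'}\big(h^N+\|e\|^2_{L^\infty H^k}\big),
$$
with $C_k'$ independent of $N$. Take $N>2C_k'$. For small $h$ a continuity argument shows that $u$ exists on all of $\cI$, and that $\|e\|_{L^\infty H^k}\lesssim h^{N-C_k'}$.

Thus $u(s_{\rm fin})\to u_0+g$ in $H^k$, while the elapsed time $T=h|\cI|\lesssim h\delta^{-d}$ tends to zero. We fix a small $h$. By continuous dependence on the source, we may finally cut off $f$ near $t=0$ and $t=T$.
\end{proof}

\section{Approximate controllability} \label{sec_control}

\noindent
In this last part we iterate Theorem \ref{thm_jump}. The scheme is a saturation argument in the sense of \cite{AS}, in which it is the support of the available forces that grows.

\subsection{Enlarging the control set}
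Fix an integer $k>d/2$. Let $\cJ$ be the set of $g\in C^\infty(M)$ with the following property: for all $u_0\in C^\infty(M)$ and $\eta>0$, there are $T<\eta$ and $f\in C_c^\infty((0,T)\times\omega)$ for which the solution of \eqref{eq_NLS} exists on $[0,T]$ and satisfies $\|u(T)-u_0-g\|_{H^k}<\eta$.

Controls can be concatenated, so $\cJ$ is closed under addition. Let $U$ be the union of all open sets $O$ with $C_c^\infty(O)\subset\cJ$. A partition of unity shows that $C_c^\infty(U)\subset\cJ$.

\begin{lem} \label{lem_sat}
The set $U$ contains $\omega$. It also contains every point $y_0$ that satisfies the hypotheses of Theorem \ref{thm_jump} for this $U$.
\end{lem}

\begin{proof}
Let $g\in C_c^\infty(\omega)$, and let $\chi\in C_c^\infty(0,1)$ have integral one. The control $f=iT^{-1}\chi(t/T)g$ gives $u(T)=u_0+g+O_{H^k}(T)$, which proves the first claim.

For the second claim, let $u$ be a smooth solution of \eqref{eq_NLS} with $f\in C_c^\infty((0,T)\times U)$. By Theorem \ref{thm_jump} it is enough to approximate $u(T)$ in time at most $2T$, using controls supported in $\omega$.

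Put $\tau=T/n$. In step $j=0,\dots,n-1$ we first let the equation run without control for the time $\tau$. We then add $-i\tau f(j\tau)\in\cJ$, with an error less than $\tau^2$ and in a time less than $\tau$. All the states that occur are smooth. Applied to $u(j\tau)$, such a step gives $u((j+1)\tau)+O_{H^k}(\tau^2)$. The uncontrolled flow for the time $\tau$ has Lipschitz constant $1+O(\tau)$ on bounded sets of $H^k$. So the final state is $u(T)+O_{H^k}(\tau)$, and we let $n\to\infty$.
\end{proof}

\begin{lem} \label{lem_cover}
We have $U=M$.
\end{lem}

\begin{proof}
We first show that $U$ is dense. Suppose that it is not, and let $O$ be the interior of $\ov U$. As $M$ is connected, there is a small geodesic ball $B\subset O$ with a boundary point $x_0\notin O$. Since $d\geq2$, there are two orthonormal vectors at $x_0$ that both point strictly into $B$. Moreover $x_0$ is a limit of points outside $\ov U$. So for a small $t>0$, the set of orthonormal pairs $(y,e,e')$ with
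$$
y\notin\ov U,\qquad \exp_y(te)\in O,\qquad \exp_y(te')\in O,
$$
is open and non-empty.

The set $\{(y,e):\exp_y(te)\in U\}$ is open and dense in $\{(y,e):\exp_y(te)\in O\}$. By Poincar\'e recurrence, almost all of its geodesics also meet $U$ at a negative time, and this is an open condition. The two projections from orthonormal pairs to the unit sphere bundle are open maps. Hence there is a pair with $y\notin\ov U$ for which both geodesics meet $U$ at a positive and at a negative time.

We choose corresponding segments. If the first geodesic is periodic, we take the first segment shorter than the minimal period, which is possible because $U$ is open. Then the first segment has no tangential self-intersections, and so it has only finitely many self-intersections. Move $y$ slightly along it to a point that is visited only once, and transport $e'$ in parallel. The new point satisfies the hypotheses of Theorem \ref{thm_jump} and lies outside $U$. This contradicts Lemma \ref{lem_sat}, and so $U$ is dense.

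Now let $y\in M$ be arbitrary. The vectors $v$ with $\exp_y(\pm v)\in U$ form an open dense subset of a small ball in $T_yM$. Their directions form an open dense subset of the unit sphere, which therefore contains two orthogonal vectors. By Lemma \ref{lem_sat} we have $y\in U$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}
All that is left is to adjust the time.

\thmOne*

\begin{proof}
We may assume that $k>d/2$. By Lemma \ref{lem_cover} we have $\cJ=C^\infty(M)$. Choose a control that steers $0$ to within $\eta/2$ of $u_1$ in a time $T_2<T/2$. By continuous dependence there is an $r>0$ such that the same control steers every state of norm less than $r$ to within $\eta$ of $u_1$. Next choose $r'>0$ so that uncontrolled solutions with data of norm less than $r'$ exist, and have norm less than $r$, up to time $T$.

Since $-u_0\in\cJ$, we can steer $u_0$ to a state of norm less than $r'$ in a time $T_1<T/2$. We then wait for the time $T-T_1-T_2$, and apply the first control.
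\end{proof}

\section{Appendix: Standard facts} \label{sec_app}

\subsection{The local theory}
For $k>d/2$ the space $H^k(M)$ is an algebra, on which $e^{it\Delta/2}$ is unitary. The contraction principle therefore gives a unique maximal solution of \eqref{eq_NLS} for $u_0\in H^k$ and $f\in L^1H^k$. It continues for as long as its $H^k$ norm is bounded, and it is smooth if $u_0$ and $f$ are smooth. The set of $(u_0,f)$ for which it exists on $[0,T]$ is open, and on this set it depends on $(u_0,f)$ in a locally Lipschitz way.

\subsection{Semiclassical analysis} \label{sec_semi}
We use the calculus of semiclassical pseudodifferential operators on $M$ as in \cite{Z}. A family of functions is microlocalized at a compact subset of $T^*M$ if it is unchanged, modulo $O(h^\infty)$ in $C^\infty$, by every compactly microlocalized operator that is the identity near that set. Egorov's theorem says that for bounded $s$, conjugation by $E(s)$ preserves the compactly microlocalized operators and transports their microsupports by the geodesic flow.

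For $\chi\in C_c^\infty(\R)$ the operator $\chi(-h^2\Delta)$ is such an operator, with principal symbol $\chi(|\xi|^2)$. Its kernel is $O(h^{-d}(1+\dist(x,x')/h)^{-N})$ for all $N$. So Schur's test gives
\begin{equation} \label{eq_lip}
\|[\chi(-h^2\Delta),a]\|_{L^2\to L^2}\lesssim\|h\nabla a\|_{L^\infty}.
\end{equation}

In a coordinate patch let $g_\zeta$, $\zeta\in T^*\R^d$, be the normalized Gaussian coherent states of width $h^{1/2}$, and let $d\mu=(2\pi h)^{-d}d\zeta$. Then
$$
u=\int\la u,g_\zeta\ra g_\zeta\,d\mu,\qquad \int|\la u,g_\zeta\ra|^2d\mu=\|u\|_{L^2}^2,\qquad \Big\|\int a(\zeta)g_\zeta\,d\mu\Big\|_{L^2}^2\leq\int|a|^2d\mu .
$$
If $u$ is microlocalized at a compact set, only the $\zeta$ near this set contribute, modulo $O(h^\infty)$. For bounded $s$ and $\zeta$, the function $E(s)g_\zeta$ has a complete asymptotic expansion in polynomials times a Gaussian of width comparable to $h^{1/2}$, centred on the geodesic with data $\zeta$ \cite{PU,CR}. In particular it is $O(h^\infty)$ at distances greater than $h^{1/2-\veps}$ from the centre.

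\subsection{Folds and Airy functions}
Suppose that a smooth map between manifolds of equal dimension has a one dimensional kernel at a point, and that its second derivative along the kernel is not in the range of the differential. Then it has a fold, that is, it takes the form $(q,\sigma)\mapsto(q,\sigma^2)$ in suitable coordinates. A smooth function that is even in $\sigma$ is a smooth function of $(q,\sigma^2)$. Both statements are due to Whitney and hold with parameters, see \cite{GG}.

The functions $e^{it^3}$ and $te^{it^3}$ have bounded primitives. So if $a$ has compact support and total variation $\|a\|_{BV}$, then
\begin{equation} \label{eq_vdc}
\Big|\int e^{i\rho^3/h}a\,d\rho\Big|\lesssim h^{1/3}\|a\|_{BV},\qquad \Big|\int e^{i\rho^3/h}\rho\,a\,d\rho\Big|\lesssim h^{2/3}\|a\|_{BV}.
\end{equation}

The operator $\p_t^2+t$ has a symmetric fundamental solution, which for $t\leq t'$ is a constant times $\operatorname{Ai}(-t)(\operatorname{Bi}+i\operatorname{Ai})(-t')$. By the asymptotics of the Airy functions it is $O((1+|t|)^{-1/4}(1+|t'|)^{-1/4})$. The substitution $t=h^{-2/3}\rho$ then gives
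\begin{equation} \label{eq_green}
|w(\rho)|\lesssim h^{-1}m(\rho)\int m\,\big|(h^2\p_\rho^2+\rho)w\big|\,d\rho,\qquad w\in C_c^\infty(\R).
\end{equation}

\end{document}
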